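\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{format=\normalfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\GV}{\mathrm{GV}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
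\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Reconstruction from Gopakumar--Vafa invariants]{Reconstructing the topology of a Calabi--Yau threefold from its Gopakumar--Vafa invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how much of a polarised Calabi--Yau threefold can be recovered from its Gopakumar--Vafa (GV) invariants. We prove that the GV invariants of genus at least $g_0$, for any $g_0$, determine (1) the GV invariants of every genus, (2) the cubic form, the second Chern class and the Hodge numbers, hence the diffeomorphism type when the threefold is simply connected with torsion-free homology, and (3) the deformation class, up to finitely many possibilities. We also find the exact quadratic growth of the largest genus with a non-zero invariant. There is no restriction on the Picard rank, and flops show that the polarisation is needed.
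\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent 0pt
\parskip 5pt

\section{Introduction}

The Gopakumar--Vafa (GV) invariants $\GV_{g,\beta}(X)$ are the integers underlying the Gromov--Witten and stable pair theories of a Calabi--Yau threefold $X$. They are constant under deformation, and a basic question is how much of $X$ they remember.

For flopping contractions this question has been studied through contraction algebras. The GV invariants give the dimension of the contraction algebra \cite{T1}, and the algebra determines the invariants \cite{HT}, but the invariants do not determine the flop \cite{BW}. For $cA_n$ singularities, Zhang \cite{Z} computes them as intersection numbers of plane curves, and shows that the invariants of different curve classes constrain one another.

This paper treats the same two themes, determination and constraints, for projective threefolds. Here the first invariants of $X$ are the cubic form on $H^2(X,\Z)$, the second Chern class and the Euler number. These enter Gromov--Witten theory through constant maps, which GV invariants do not count. We show that they can nevertheless be recovered from the GV invariants, and that the invariants of bounded genus can be recovered along with them.

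In the physics literature the classical data serve as input. They are needed to compute GV invariants by mirror symmetry \cite{HKQ}, and they are used alongside GV invariants to reconstruct the K\"ahler moduli space \cite{GHMMR}. The closest results to ours concern Picard rank one. Liu--Ruan \cite{LiuR} and Liu \cite{Liu} prove Castelnuovo bounds on the genus. Assuming the Bayer--Macr\`i--Toda conjecture, Alexandrov--Feyzbakhsh--Klemm--Pioline--Schimannek \cite{AFKPS} express stable pair invariants near this bound through counts of two-dimensional sheaves, by formulae in which the classical data are visible. In higher Picard rank, the invariants near the bound only see the surfaces of least degree, whose classes need not span $H^2(X,\Q)$. The main task is to reach all the other surfaces.

\subsection{Reconstruction}
Throughout, a \emph{Calabi--Yau threefold} is a smooth complex projective threefold $X$ with $\omega_X\cong\cO_X$ and $H^1(\cO_X)=0$. Write $\N_1(X)$ for $H_2(X,\Z)$ modulo torsion, and $\N^1(X)$ for its dual. The following is the main result.

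\begin{theorem}[\S\ref{sec:recon}]\label{main}
Let $X$ and $X'$ be Calabi--Yau threefolds with ample classes $H$ and $H'$, and let $\Phi\colon\N_1(X)\to\N_1(X')$ be a group isomorphism with $\Phi^*H'=H$. Suppose that, for every $\varepsilon>0$, the equality
\begin{equation}\label{agree}
\GV_{g,\beta}(X)=\GV_{g,\Phi(\beta)}(X')
\end{equation}
holds for all but finitely many $(g,\beta)$ with $g\geq\varepsilon(H\cdot\beta)^2$. Then the following hold.
\begin{enumerate}
\item The equality \eqref{agree} holds for all $g$ and $\beta$.
\item $(\Phi^*L)^3=L^3$ and $c_2(X)\cdot\Phi^*L=c_2(X')\cdot L$ for all $L\in\N^1(X')$.
\item $X$ and $X'$ have the same Hodge numbers, and $|H_1(X,\Z)|=|H_1(X',\Z)|$.
\end{enumerate}
\end{theorem}

The hypothesis is satisfied if \eqref{agree} holds for all $g\geq g_0$, for some $g_0$. The condition on $H$ only says that degrees of curves agree. No intersection numbers of divisors are assumed to match.

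\begin{cor}[\S\ref{sec:recon}]\label{diffeo}
Fix $X$, and let $X'$ be as in \textnormal{\ref{main}}.
\begin{enumerate}
\item If $X$ and $X'$ are simply connected with torsion-free homology, then they are diffeomorphic.
\item The possible $X'$ lie in finitely many deformation families.
\end{enumerate}
\end{cor}

We do not know whether $X'$ must be deformation equivalent to $X$.

\subsection{Growth}
The proof of \ref{main} begins with the range in which the genus is as large as possible. Let $g_{\max}(d)$ be the supremum of those $g$ for which $\GV_{g,\beta}\neq0$ for some $\beta$ with $H\cdot\beta=d$.

\begin{theorem}[\ref{growth}]
For every Calabi--Yau threefold $X$ and ample class $H$, there are a positive integer $m$ and a number $\lambda\in\frac12\Z$ such that
\[
g_{\max}(d)\leq\frac{(d+\lambda)^2}{2m}+O(1),
\]
and the two sides differ by a bounded amount along an infinite arithmetic progression.
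\end{theorem}

\subsection{Obstructions}
By \ref{main}, if one alters the GV invariants of a polarised Calabi--Yau threefold in finitely many genera, the result is never realised by another one. The set of classes carrying non-zero invariants is also constrained.

\begin{cor}[\ref{lattice}]
For any $g_0$, the subgroup of $\N_1(X)$ generated by the classes $\beta$ with $\GV_{g,\beta}\neq0$ for some $g\geq g_0$ contains every product of two divisor classes. In particular it has finite index.
\end{cor}

A flop changes the cubic form while preserving all GV invariants of positive genus, so the common ample class in \ref{main} cannot be omitted (see \ref{flop}).

\subsection{Method}
In \S\ref{sec:eq} we show that, in large genus, the stable pair series satisfies a $q$-difference equation whose coefficients count two-dimensional sheaves. Wall-crossing between curves and such sheaves appears in \cite{T2,FT,AFKPS}; the version here uses only coherent sheaves and Reider's method \cite{Rei}. In \S\ref{sec:lead} and \S\ref{sec:unique} we prove, by induction on the degree of the surfaces, that the series determines this equation. The intersection form on each surface is then read off from the invariance of the coefficients under line bundles. Finally we need ample surfaces to contribute non-trivially. This is shown in \S\ref{sec:ample}, following Feyzbakhsh--Thomas \cite{FT}, and is the only place where the recent inequality \ref{BG} is used.

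\subsection*{Conventions}
\begin{enumerate}
\item We fix an ample line bundle $\cO(1)$ with class $H$, and set $h=H^3$. Intersection products are written by juxtaposition, and $\N_1$ is identified with $H^4(X,\Z)$ modulo torsion.
\item For $D\in\N^1$, set $\deg D=H^2D$, $\lambda_D=HD^2/2$ and $p(D)=D^3/6+c_2(X)D/12$.
\item For a sheaf $E$, set $\deg E=H^2\ch_1(E)$ and $d(E)=-H\ch_2(E)$. Its torsion subsheaf is $E_{\tor}$, and its \emph{class} is its Chern character.
\item Implied constants may depend on all data that have been fixed, but not on the parameter tending to infinity.
\end{enumerate}

\section{Preliminaries and Recap}

\subsection{Algebraic Preliminaries}
Let $\A$ be the ring of series $f=\sum_{\beta\in\N_1}f_\beta(q)x^\beta$, with $f_\beta\in\C(\!(q)\!)$, that are supported in some closed convex cone on which $H$ is positive away from $0$. For $D\in\N^1$, define $\C(\!(q)\!)$-linear operators by
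\[
T_Dx^\beta=q^{-D\beta}x^\beta,\qquad \partial_Dx^\beta=(D\beta)x^\beta .
\]
The first is a ring automorphism, and the second is a derivation.

\begin{definition}
A series $f\in\A$ is \emph{subquadratic} if for each $\varepsilon>0$ there is $C$ such that $\ord_qf_\beta\geq-\varepsilon(H\beta)^2-C\,H\beta$ for all $\beta$.
\end{definition}

Subquadratic series form a subring, which is closed under $f\mapsto\exp f$ and $f\mapsto\log(1+f)$ when $f_0=0$. It is preserved by $T_D$, since $D\beta=O(H\beta)$ on the support of any $f\in\A$.

\subsection{Geometric Preliminaries}

\subsubsection{GV invariants}
Let $P_{n,\beta}$ be the stable pair invariants of $X$ \cite{PT}, summed over the integral classes lifting $\beta\in\N_1$, and set
\[
Z=\sum_{\beta,n}P_{n,\beta}(-q)^nx^\beta\in\A .
\]
By \cite{IP,DIW}, the GV invariants defined from Gromov--Witten theory are integers, and for fixed $\beta$ they vanish when $g\gg0$. By Pardon's theorem \cite{P} they satisfy
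\begin{equation}\label{GV}
\log Z=\sum_{\beta\neq0}\sum_{g\geq0}\sum_{r\geq1}\frac{\GV_{g,\beta}}{r}\,(2-q^r-q^{-r})^{g-1}x^{r\beta}.
\end{equation}
If $I_{n,\beta}$ are the Donaldson--Thomas invariants of ideal sheaves, then by \cite{B}
\begin{equation}\label{DTPT}
\sum_{\beta,n}I_{n,\beta}(-q)^nx^\beta=I_0(q)\,Z\qquad\text{with }I_0(q)\in1+q\Z[\![q]\!].
\end{equation}

\subsubsection{Two-dimensional sheaves}
For a two-dimensional sheaf $F$, set $\sigma(F)=d(F)/\deg F$. This is the negative of the usual slope. We call $F$ \emph{semistable} if it is pure and $\sigma(F')\geq\sigma(F)$ for all non-zero $F'\subseteq F$. We use the following standard facts; see \cite[\S\S1.7, 3.3]{HL} and \cite[4.4]{La}.
\begin{enumerate}[label=(B\arabic*)]
\item Effective divisors of bounded degree form a bounded family.
\item Semistable two-dimensional sheaves with $\deg$ and $\sigma$ bounded, and $\ch_3$ bounded below, form a bounded family. So do semistable one-dimensional sheaves with a given Hilbert polynomial.
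\item The number $h^0(F)$ is bounded for pure two-dimensional $F$ of bounded degree whose Harder--Narasimhan (HN) factors have $\sigma$ bounded below.
\item There is $C$ such that $\chi(\cO_Y)\geq-C(H[Y])^2$ for all subschemes $Y\subset X$ of dimension at most one. In particular $\ord_qZ_\beta\geq-C(H\beta)^2$.
\end{enumerate}

\begin{notation}
For $u=(D,\gamma,k)\in\N^1\times\N_1\times\Z$ with $\deg D>0$, set
\begin{align*}
v(u)&=\bigl(0,\,D,\,-\tfrac12D^2-\gamma,\,\tfrac16D^3-k\bigr), & \chi_u&=p(D)-k-D\gamma,\\
\sigma(u)&=\frac{H\gamma+\lambda_D}{\deg D}, & \delta(u)&=k+\frac{(H\gamma+\lambda_D)^2}{2\deg D}.
\end{align*}
\end{notation}

Every two-dimensional sheaf has class $v(u)$ for a unique $u$. Multiplying $v(u)$ by $e^{-L}$, where $L\in\N^1$, replaces $u$ by its \emph{twist by $L$},
\begin{equation}\label{twist}
\bigl(D,\ \gamma+DL,\ k-L\gamma-\tfrac12(D^2L+DL^2)\bigr).
\end{equation}
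Twisting by $H$ increases $\sigma$ by one and preserves $\delta$.

\begin{lemma}\label{depth}
Fix $M$ and $\delta_0$. The triples $u$ of semistable sheaves with $\deg D\leq M$ and $\delta(u)\leq\delta_0$ form finitely many orbits under twisting by $H$. In particular $\delta$ is bounded below on semistable sheaves $F$ of degree at most $M$, so that
\[
\ch_3(F)\leq\tfrac12\sigma(F)\,d(F)+O(1).
\]
\end{lemma}
\begin{proof}
Twist so that $0\leq\sigma<1$, then apply (B1) and (B2).
\end{proof}

\subsection{Recap}
We recall two results. For the first, consider the Hall algebra of coherent sheaves on $X$, in which the left factor of a product is the subsheaf. For $\sigma\in\Q$, let $\epsilon_\sigma=\sum_{\sigma(u)=\sigma}\epsilon_u$ be the logarithm of the stack of semistable two-dimensional sheaves with this value of $\sigma$, together with the zero sheaf.

\begin{theorem}\cite[3.11, 5.14, 5.15]{JS}\label{JS}
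There is a Lie subalgebra of the Hall algebra, containing each $\epsilon_u$ and the stack of rank one torsion-free sheaves of each class, and a class-preserving homomorphism $\Psi$ from it to the Lie algebra over $\Q$ with basis $\{\mathsf c_v\}$ and bracket
\[
[\mathsf c_v,\mathsf c_w]=(-1)^{\chi(v,w)}\chi(v,w)\,\mathsf c_{v+w}.
\]
If all semistable sheaves of class $v$ are stable, then $\Psi$ sends their stack to $-\mathsf c_v$ times the Behrend-weighted Euler characteristic of their moduli scheme.
\end{theorem}

\begin{notation}
Define $J(u)\in\Q$ by $\Psi(\epsilon_u)=-J(u)\mathsf c_{v(u)}$, and set $\Omega(u)=(-1)^{k+\chi_u}J(u)$. Let $\cD$ be the set of $D\in\N^1$ such that $J(D,\gamma,k)\neq0$ for some $\gamma$ and $k$.
\end{notation}

The invariant $J$ is unchanged by \eqref{twist}, and vanishes unless there is a semistable sheaf of class $v(u)$.

The second result concerns tilt stability \cite{BMT,BMS}. For $b\in\mathbb R$, write $\ch^b=e^{-bH}\ch$, and let $\cA^b$ be the tilt of $\operatorname{coh}X$ at the value $b$ of the slope $\deg/(h\ch_0)$. For $\alpha>0$, semistability in $\cA^b$ is defined by
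\[
\nu_{\alpha,b}=\frac{H\ch_2^b-\frac12\alpha^2h\ch_0}{H^2\ch_1^b},
\]
with value $+\infty$ when the denominator vanishes. A semistable two-dimensional sheaf $F$ is $\nu_{\alpha,b}$-semistable for $\alpha\gg0$, and its walls are semicircles centred at $b=-\sigma(F)$. Along the largest wall, $F$ is an extension in $\cA^b$ of two semistable objects of the same slope and of non-zero rank.

The Bayer--Macr\`i--Toda inequality, with a correction term $\Gamma\cdot\ch_1^b$ for a fixed curve class $\Gamma$, is now known at large volume; see \cite{Rek,LLPZ}, and \cite{CF} for the earlier weak form. We only need the case of two-dimensional sheaves, where the correction is at most a constant times the degree.

\begin{theorem}\label{BG}
There are $\alpha_0$ and $C$, depending only on $(X,H)$, with the following property. If a two-dimensional sheaf $F$ is $\nu_{\alpha,b}$-semistable, where $b=-\sigma(F)$ and $\alpha\geq\alpha_0$, then $\ch_3^b(F)\leq(\alpha^2/6+C)\deg F$.
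\end{theorem}

\section{Sheaves on Ample Surfaces}\label{sec:ample}

This section shows that $aH\in\cD$ for $a\gg0$. Under the uncorrected Bayer--Macr\`i--Toda conjecture, the result is a special case of \cite[Theorems 1 and 2]{FT}. We follow their strategy, and give the proof in order to accommodate the correction term.

\begin{prop}\label{ample}
Set $\tau=|H_1(X,\Z)|$ and $p=p(aH)$. For all $a\gg0$,
\[
J(aH,0,0)=(-1)^{p-1}\tau^2p,\qquad J(aH,0,1)=(-1)^{p-1}\tau^2(p-1)\chi_{\mathrm{top}}(X).
\]
\end{prop}
\begin{proof}
Let $k\in\{0,1\}$, and let $F$ be semistable of class $v(aH,0,k)$.

(1) We first describe the largest wall for $F$.

At $b=-a/2$ we have $\ch_3^b(F)=a^3h/24-k$. By \ref{BG}, $F$ has a wall whose radius satisfies $R^2\geq a^2/4-O(1)$. Its endpoints $b_\pm=-a/2\pm R$ satisfy $b_+\geq-O(1/a)$ and $b_-\leq-a+O(1/a)$. Let $F_1\to F\to F_2$ be the corresponding sequence. Then $F_1$ is a sheaf of rank $r\geq1$, and
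\[
0\leq\deg F_1-rbh\leq ah\qquad\text{for }b_-\leq b\leq b_+ .
\]
Hence $r=1$ and $\deg F_1=0$. With $K=\mathcal H^{-1}(F_2)$ and $Q=\mathcal H^0(F_2)$, there is an exact sequence
\[
0\to K\to F_1\to F\to Q\to0 .
\]
Since $F_1,F_2\in\cA^b$ along the wall, $\deg(F_1/(F_1)_{\tor})\geq0$ and $\deg K\leq-ah$. Thus $(F_1)_{\tor}$ and $Q$ have dimension at most one. A sheaf of dimension at most one has no non-zero map to a semistable object of finite slope. It follows that $F_1$ is torsion-free and that $K$ is reflexive, so $K$ is a line bundle. Write $F_1=I_Y\otimes L$ with $\dim Y\leq1$. Then $H^2L=0$, and $c_1(K)=L-aH$ in $\N^1$.

(2) We next show that $L$ is numerically trivial, $Q=0$, and $Y$ is finite of length $k$.

The equation $\nu_{R,-a/2}(F_1)=0$ gives $H[Y]-HL^2/2\leq O(1)$. By the Hodge index theorem $HL^2\leq0$, so $H[Y]$ is bounded. Comparing $\ch_2$ gives $aHL=[Y]-[Q]$. Hence $H[Q]=H[Y]$, and $aHL$ lies in a finite set independent of $a$. For large $a$ this forces $HL=0$, and so $L=0$ in $\N^1$ by hard Lefschetz. Comparing $\ch_3$ now gives $\chi(Q)=\chi(\cO_Y)-k$, which is bounded below by (B4).

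Suppose that $Q\neq0$. No non-zero subsheaf $Q'\subseteq Q$ lifts to $F_2$, so
\[
H^1(Q'\otimes K^{-1})^*\cong\Ext^2(Q',K)\neq0 .
\]
In particular $Q$ is pure of dimension one. Taking $Q'$ to be its first HN factor, (B2) shows that the slopes of $Q\otimes K^{-1}$ are bounded above. Hence $\chi(Q)+aH[Q]$ is bounded above, which is impossible for large $a$. So $Q=0$, and the claim follows.

(3) Finally we determine the moduli scheme.

By (2), $F$ is the cokernel of a non-zero map $L'(-a)\to I_Y\otimes L$, where $L$ and $L'$ are among the $\tau$ torsion line bundles. Up to scalars, such maps are parametrised by a smooth variety $\mathcal P$ of dimension $p-1+2k$. It is the union of $\tau^2$ copies of $\mathbb P^{p-1}$ if $k=0$, and of $\tau^2$ bundles over $X$ with fibre $\mathbb P^{p-2}$ if $k=1$.

Conversely, any such cokernel has finite colength in $\cO_S\otimes L$, for a divisor $S$ of class $aH$. It is stable, because every divisor $0<S'<S$ satisfies $\sigma(\cO_{S'})\leq\deg S'/2h<a/2$. It determines $S$ and $Y$. It also determines $L$, which is the only torsion line bundle with a non-zero map to $\cO_S\otimes L$. Thus $\mathcal P$ maps bijectively to the moduli scheme.

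Now $\dim\Hom(K,F)=p-k-1$ and $\Ext^2(F_1,K)\cong H^1(F_1\otimes K^{-1})^*=0$. The long exact sequences of $0\to K\to F_1\to F\to0$ therefore give
\[
\dim\Ext^1(F,F)\leq p-k-1+\dim\Ext^1(F_1,F_1)=p-1+2k .
\]
So the moduli scheme is smooth of the same dimension as $\mathcal P$, and $J(aH,0,k)=(-1)^{\dim\mathcal P}\chi_{\mathrm{top}}(\mathcal P)$.
\end{proof}

\section{A Difference Equation for Stable Pairs}\label{sec:eq}

In \S\ref{sec:cores} we remove from a rank one sheaf all of its two-dimensional quotients with small degree and large $\sigma$. In \S\ref{sec:bound} we bound $\ch_3$ of what remains, and in \S\ref{sec:equation} we turn this bound into an equation for $Z$. Throughout, $M\geq1$ is a fixed integer and $s$ is a sufficiently large integer.

\subsection{Cores}\label{sec:cores}

\begin{notation}
Set $\ell(E)=d(E)-s\deg E$, and for $E$ of rank one set $\rho(E)=-\deg(E/E_{\tor})$.
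\begin{enumerate}
\item $\cF=\cF_s$ consists of the zero sheaf and the pure two-dimensional sheaves whose HN factors all have $\sigma\geq s$.
\item $\cR$ is the set of rank one classes with $\deg\leq0$ and $\ell\leq(M+\frac12)s$.
\item $\cV=\cV_{M,s}$ consists of the sheaves $E$ with class in $\cR$ such that $E_{\tor}\in\cF$ and $\rho(E)\leq M$.
\item A subsheaf $E'$ of $E\in\cV$ is \emph{admissible} if $E'\in\cV$ and $E/E'\in\cF$. We call $E\in\cV$ a \emph{core} if it has no proper admissible subsheaf.
\end{enumerate}
\end{notation}

The class $\cF$ is closed under subsheaves and extensions, and $\ell\geq0$ on $\cF$. So $\cR$ is closed under subtracting classes of objects of $\cF$. For $E\in\cV$ we have $-M\leq\deg E\leq0$ and $\deg E_{\tor}\leq\rho(E)\leq M$. Moreover, if $E$ has rank one and $E_{\tor}\in\cF$, then the Hodge index theorem applied to $E/E_{\tor}$ gives
\begin{equation}\label{hodge}
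d(E)\geq-\frac{\rho(E)^2}{2h},\qquad \ell(E)\geq s\rho(E)-\frac{\rho(E)^2}{2h}.
\end{equation}

\begin{lemma}\label{gap}
Fix $M'$. For $s\gg0$, if $E\in\cV$ and $E\to Q$ is a surjection with $Q\in\cF$ and $\deg Q\leq M'$, then its kernel is admissible.
\end{lemma}
\begin{proof}
The kernel has class in $\cR$, its torsion lies in $\cF$, and it has $\rho\leq M+M'$. For large $s$, \eqref{hodge} excludes $M+1\leq\rho\leq M+M'$.
\end{proof}

\begin{lemma}\label{core}
Every $E\in\cV$ has a unique admissible subsheaf which is a core.
\end{lemma}
\begin{proof}
If $E_1$ and $E_2$ are admissible, then $E/(E_1\cap E_2)$ embeds in $E/E_1\oplus E/E_2$. So it lies in $\cF$ and has degree at most $2M$, and $E_1\cap E_2$ is admissible by \ref{gap}. A strict inclusion of admissible subsheaves changes the degree, hence there is a least admissible subsheaf $E_0$. Admissibility is transitive, so $E_0$ is a core. It is admissible in every other admissible subsheaf, which gives uniqueness.
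\end{proof}

\subsection{A bound for cores}\label{sec:bound}
The following vanishing is proved by Reider's method.

\begin{lemma}\label{reider}
There is an integer $c\geq0$, depending only on $(X,H,M)$, such that $H^2(E(s+c))=0$ for all $s\gg0$ and all cores $E$.
\end{lemma}
\begin{proof}
By (B1), choose $c$ such that $\cO_S(S)(-c)\in\cF_0$ for all effective divisors $S$ of degree at most $2M+1$. Set $t=s+c$. If $H^2(E(t))\neq0$, then by Serre duality there is a non-split extension
\[
0\to\cO(-t)\to V\to E\to0 .
\]
The sheaf $V_{\tor}$ embeds in $E_{\tor}$, so lies in $\cF$. Thus $\overline V=V/V_{\tor}$ satisfies
\[
\deg\overline V=-th-f\ \text{ with }0\leq f\leq M,\qquad H\ch_2(\overline V)\geq\tfrac12t^2h-(M+\tfrac12)s .
\]
For large $s$ this violates the Bogomolov inequality. So there is an exact sequence $0\to A\to\overline V\to B\to0$, with $A$ and $B$ torsion-free of rank one and $\deg A>\deg B$.

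If $\cO(-t)\subseteq A$, then $A/\cO(-t)$ is a subquotient of $E_{\tor}$. This gives $\deg A\leq-th+M$, contradicting $\deg A>\deg B$. Hence $\cO(-t)$ embeds in $B$. It follows that $B^{**}=\cO(S)(-t)$ for a divisor $S\geq0$, and that
\[
Q=B/\cO(-t)\subseteq\cO_S(S)(-t)
\]
is a quotient of $E$. Since the extension does not split, $S\neq0$.

Set $j=\deg S=\deg Q$. Then $\deg B=j-th$ and $\deg A=-f-j$, so $2j<th-f$. The Hodge index theorem applied to $A$ and $B$ gives
\[
t^2h^2-(2M+1)sh\leq(f+j)^2+(th-j)^2 .
\]
Therefore $j(th-f)\leq2j(th-f-j)\leq f^2+(2M+1)sh$, and so $j\leq2M+1$ for large $s$. By the choice of $c$ we have $Q\in\cF$. By \ref{gap}, $E$ is not a core.
\end{proof}

\begin{prop}\label{bound}
Fix $\varepsilon>0$. For $s\gg0$, every core $E$ with $\ch_1(E)=0$ satisfies
\[
\ch_3(E)<\tfrac12s\,d(E)+\varepsilon s^2 .
\]
\end{prop}
\begin{proof}
(1) We first prove that any core $E$ with $\ch_1(E)=-D$, where $D$ is effective or zero, satisfies $\ch_3(E)\leq s\,d(E)+O(s)$.

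Take $t=s+c$ as in \ref{reider}. By (B3), $h^0(E_{\tor}(t))=O(1)$. The sheaf $E/E_{\tor}$ embeds in a line bundle of class $-D-\ch_1(E_{\tor})$, and there are finitely many such classes by (B1). Kodaira vanishing then gives $h^0(E(t))\leq p(tH-D)+O(1)$. On the other hand, by Riemann--Roch,
\[
\chi(E(t))=p(tH-D)+\ch_3(E)-t\,d(E)+O(s).
\]
By \ref{reider}, $\chi(E(t))\leq h^0(E(t))$. The claim follows, since $d(E)\leq(M+\frac12)s$.

(2) Now let $\ch_1(E)=0$. Fix an integer $r>(M+1)/\varepsilon$, and set $s_0=\lceil s/r\rceil$ and $M_0=r(M+1)$. Then $E\in\cV_{M_0,s_0}$. Let $E_0\subseteq E$ be the core given by \ref{core} for these parameters, and set $F=E/E_0$.

We have $\deg F\leq M_0$. If the last HN factor of $F$ had $\sigma\geq s$, then \ref{gap} would contradict the fact that $E$ is a core in $\cV_{M,s}$. So every HN factor of $F$ has $s_0\leq\sigma<s$, and \ref{depth} gives $\ch_3(F)\leq\frac12s\,d(F)+O(1)$. Further, $d(E_0)\leq d(E)$, and $d(F)\leq d(E)+O(1)$ by \eqref{hodge}. Applying (1) to $E_0$,
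\[
\ch_3(E)\leq\tfrac12s\,d(E)+s_0\,d(E)+O(s).
\]
The statement follows from the choice of $r$.
\end{proof}

\subsection{The equation}\label{sec:equation}

\begin{definition}\label{operator}
For $u=(D,\gamma,k)$, set $\Delta_u=x^\gamma q^k(\chi_u-\partial_D)T_D$. For a sequence $u_i=(D_i,\gamma_i,k_i)$, $1\leq i\leq r$, set
\[
\sigma_i=\sigma(u_i)+\frac{HD_i(D_1+\dots+D_{i-1})}{\deg D_i},
\]
and let $N(u_1,\dots,u_r)$ be the number of permutations fixing $(\sigma_1,\dots,\sigma_r)$. Define
\[
U_{M,s}=1+\sum_{r\geq1}\ \sum_{\substack{\deg D_1+\dots+\deg D_r\leq M\\ s\leq\sigma_1\leq\dots\leq\sigma_r}}\frac{\Omega(u_1)\cdots\Omega(u_r)}{N(u_1,\dots,u_r)}\,\Delta_{u_1}\cdots\Delta_{u_r}.
\]
\end{definition}

For large $s$ every $\gamma_i$ occurring here has positive degree. The following is the main result of this section.

\begin{theorem}\label{equation}
Fix $M$ and $\varepsilon>0$. For $s\gg0$, the coefficient of $x^\beta q^n$ in $U_{M,s}Z$ vanishes whenever
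\[
H\beta\leq(M+\tfrac12)s\qquad\text{and}\qquad -n\geq\tfrac12s\,H\beta+\varepsilon s^2 .
\]
\end{theorem}
\begin{proof}
Let $\cI\subseteq\cV$ consist of the torsion-free sheaves, and $\cW\subseteq\cV$ of the cores.

(1) We first check finiteness. Consider decompositions $w=w_0+v_1+\dots+v_r$ of a fixed $w\in\cR$, where $w_0$ is the class of a sheaf in $\cI$ and each $v_i$ is the class of a semistable sheaf in $\cF$. Then $\sum\deg v_i\leq M$, so there are finitely many choices of $r$ and of the first Chern classes. All summands have $\ell\geq0$, so each has bounded $\ell$. By \ref{depth} and (B4), each has $\ch_3$ bounded above, and hence also below. By (B2) there are finitely many decompositions, and there are none if $\ch_3(w)$ is large compared to the other components of $w$.

Thus all sums below are finite in each class. Also $\cV$ and $\cW$ are constructible in each class, since $\cV$ and $\cV\setminus\cW$ are images of stacks of extensions of finite type.

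(2) The torsion filtration and \ref{core} give the Hall algebra identities
\[
1_{\cF}*1_{\cI}=1_{\cV}=1_{\cW}*1_{\cF}
\]
in every class in $\cR$. Indeed both filtrations are unique, and conversely an extension of either kind with class in $\cR$ has torsion in $\cF$ and $\rho\leq M$. By the HN filtration, $1_{\cF}=\prod_{\sigma\geq s}\exp(\epsilon_\sigma)$, with $\sigma$ increasing from left to right. So in every class in $\cR$,
\begin{equation}\label{hall}
1_{\cW}=1_{\cF}*1_{\cI}*1_{\cF}^{-1}=\prod_{\sigma\geq s}\exp(\operatorname{ad}\epsilon_\sigma)\,(1_{\cI}).
\end{equation}
Write $w(\beta,n)=(1,0,-\beta,-n)$. For $(\beta,n)$ as in the statement, the left side of \eqref{hall} vanishes in class $w(\beta,n)$ by \ref{bound}.

(3) It remains to apply $\Psi$ to the right side. For $u=(D,\gamma,k)$ and $w_0=e^{-D}w(\beta_0,n_0)$, we compute
\[
w_0+v(u)=w(\beta_0+\gamma,\ n_0+k-D\beta_0),\qquad \chi(w_0,v(u))=\chi_u-D\beta_0 .
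\]
By \ref{JS}, the bracket with $\Psi(\epsilon_u)$ sends $(-1)^{n_0}\mathsf c_{w_0}$ to
\[
\Omega(u)\,(\chi_u-D\beta_0)\cdot(-1)^{n_0+k-D\beta_0}\,\mathsf c_{w_0+v(u)} .
\]
This is the action of $\Omega(u)\Delta_u$ on $x^{\beta_0}q^{n_0}$. The calculation is unchanged if all classes are multiplied by the class of a line bundle.

In a term of \eqref{hall}, write the class of the $i$th factor from the left as $e^{-(D_1+\dots+D_{i-1})}v(u_i)$. Its value of $\sigma$ is $\sigma_i$. The remaining class is $e^{-(D_1+\dots+D_r)}w(\beta_0,n_0)$, in which $\Psi(1_{\cI})$ has coefficient $-\tau I_{n_0,\beta_0}$, where $\tau=|H_1(X,\Z)|$. This proves the statement with the series \eqref{DTPT} in place of $Z$. Finally, $U_{M,s}$ commutes with multiplication by $I_0(q)^{-1}$, and this multiplication preserves the stated vanishing.
\end{proof}

\section{Leading Terms and Growth}\label{sec:lead}

Fix $m\geq1$. In \S\ref{sec:types} we study the terms of $U_{m,s}$ that involve a single divisor of degree $m$, and show that they can be separated from one another. In \S\ref{sec:growth} we apply this to the least possible $m$.

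\subsection{Separating the terms}\label{sec:types}

\begin{definition}
Let $\xi\in\N_1$ with $H\xi=m$, and let $\lambda\in\frac m2+\Z$. The map
\[
\phi_{\xi,\lambda}(\beta,n)=\bigl(\beta+\xi,\ n-H\beta-\lambda-\tfrac m2\bigr)
\]
preserves $\delta_\lambda(\beta,n)=n+(H\beta+\lambda)^2/2m$. A function $f\colon\N_1\times\Z\to\C$ has \emph{type $(\xi,\lambda)$} if the following hold.
\begin{enumerate}
\item For each $\delta_0$, the support of $f$ meets only finitely many orbits of $\phi_{\xi,\lambda}$ with $\delta_\lambda\leq\delta_0$.
\item On each orbit, $j\mapsto f(\phi_{\xi,\lambda}^j(\beta,n))$ is a finite sum of functions $c^jP(j)$, with $c\in\C^*$ and $P$ a polynomial.
\end{enumerate}
\end{definition}

\begin{notation}\label{fDi}
Let $D\in\cD$ have degree $m$, and let $G\in\A$ be subquadratic with $G_0=1$. Set
\[
A_D=G\cdot T_DZ,\qquad B_D=G\cdot\partial_DT_DZ,\qquad \Theta_D=\sum_{\gamma,k}\Omega(D,\gamma,k)x^\gamma q^k .
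\]
Thus $G\cdot\Delta_uZ=x^\gamma q^k(\chi_uA_D-B_D)$. Let $A_{D,i}$ and $B_{D,i}$ be the parts of $A_D$ and $B_D$ with $H\beta=i$. We identify a series with its coefficient function on $\N_1\times\Z$, and for $i\geq0$ set
\[
f_{D,i}=\sum_{u=(D,\gamma,k)}\Omega(u)\,x^\gamma q^k\,(\chi_uA_{D,i}-B_{D,i}).
\]
\end{notation}

\begin{lemma}\label{type}
The function $f_{D,i}$ has type $(\xi,\lambda)=(HD,\lambda_D-i)$. Moreover there is $c_D\in\C^*$, independent of $i$, such that for fixed $(\beta,n)$,
\[
f_{D,i}(\phi^j_{\xi,\lambda}(\beta,n))=c_D^j\Bigl(\tfrac m2\,(\Theta_DA_{D,i})(\beta,n)\,j^2+O(j)\Bigr).
\]
In particular $f_{D,0}\neq0$.
\end{lemma}
\begin{proof}
A monomial $x^{\beta_0}q^{n_0}$ of $A_{D,i}$ or $B_{D,i}$ contributes to $f_{D,i}(\beta,n)$ through $u=(D,\beta-\beta_0,n-n_0)$, and then $\delta_\lambda(\beta,n)=\delta(u)+n_0$. There are finitely many $\beta_0$, and $n_0$ is bounded below. So \ref{depth} shows that each coefficient is a finite sum, and gives the first condition.

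Applying $\phi_{\xi,\lambda}$ twists $u$ by $H$. This multiplies $\Omega(u)$ by the constant $c_D=(-1)^{HD^2}$. By \eqref{twist}, the twist of $u$ by $jH$ has $\chi$ equal to a quadratic polynomial in $j$ with leading term $mj^2/2$. This gives the second condition and the formula. The last claim holds since $A_{D,0}=1$.
\end{proof}

We next choose the cutoff $s$ in terms of the coefficient being examined. For $K>0$, the \emph{$K$-range} is the set of $(\beta,n)$ such that $d=H\beta$ satisfies
\[
n\leq-\frac{d^2}{2m}+Kd .
\]

\begin{lemma}\label{cutoff}
Fix a sufficiently small $\eta>0$, then $K>0$, and then a sufficiently large $i_0$. For $(\beta,n)$ in the $K$-range with $d\gg0$, set $s=\lceil(1-\eta)d/m\rceil$. Then the coefficient of $x^\beta q^n$
\begin{enumerate}
\item in $G\cdot U_{m,s}Z$ is zero,
\item in $G\cdot\sum\Omega(u)\Delta_uZ$, summed over $u=(D,\gamma,k)$ with $\sigma(u)\geq s$, is $\sum_{i\leq i_0}f_{D,i}(\beta,n)$.
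\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\eta\leq1/(2m+1)$, then $d\leq(m+\frac12)s$. For large $d$,
\[
-n-\tfrac12sd\geq\frac{\eta d^2}{2m}-O(d)\geq\frac{\eta s^2}{3}.
\]
Since $G$ is subquadratic, its terms of degree at most $d$ have $q$-order at least $-\eta s^2/6$. Now apply \ref{equation} with $\varepsilon=\eta/6$.

(2) By (B4) there is $C_1>0$ such that each monomial $x^{\beta_0}q^{n_0}$ of $A_{D,i}$ or $B_{D,i}$ has $n_0\geq-C_1i^2$. Take $\eta\leq1/(2m(C_1+1))$. For $u=(D,\beta-\beta_0,n-n_0)$, the condition $\sigma(u)\geq s$ reads
\[
i\leq d-ms+\lambda_D=\eta d+O(1).
\]
When it holds,
\[
\delta(u)=n-n_0+\frac{(d-i+\lambda_D)^2}{2m}\leq(C_1+1)i^2-\frac{id}{m}+O(d)\leq-\frac{id}{2m}+O(d).
\]
By \ref{depth}, $\Omega(u)=0$ unless $i$ is bounded by a constant independent of $d$. Take $i_0$ at least this constant. For $i\leq i_0$ and large $d$, the condition $\sigma(u)\geq s$ is automatic.
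\end{proof}

\begin{lemma}\label{separate}
Let $(\beta_j,n_j)=\phi_{\xi,\lambda}^j(\beta,n)$. Then for some $K$, these points lie in the $K$-range for all $j\gg0$. If $f$ has type $(\xi',\lambda')\neq(\xi,\lambda)$ with $\lambda'\leq\lambda$, then $f(\beta_j,n_j)=0$ for $j\gg0$.
\end{lemma}
\begin{proof}
The first claim holds because $\delta_\lambda(\beta_j,n_j)$ is constant. If $\lambda'<\lambda$, then $\delta_{\lambda'}(\beta_j,n_j)\to-\infty$, whereas $\delta_{\lambda'}$ is bounded below on the support of $f$. If $\lambda'=\lambda$, then $\xi$ and $\xi'$ are distinct classes of the same degree. So the points $(\beta_j,n_j)$ lie in distinct orbits of $\phi_{\xi',\lambda}$, and only finitely many of these meet the support of $f$.
\end{proof}

\subsection{Growth}\label{sec:growth}
By \ref{ample}, the set $\cD$ is non-empty.

\begin{theorem}\label{growth}
Let $m$ be the least degree of a class in $\cD$, and choose $D\in\cD$ of degree $m$ with $\lambda=\lambda_D$ maximal. Set $b(d)=(d+\lambda)^2/2m$.
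\begin{enumerate}
\item $g_{\max}(d)\leq b(d)+O(1)$.
\item Choose $u=(D,\gamma,k)$ with $J(u)\neq0$ and with $k$ minimal for this $\gamma$, and let $u_j=(D,\gamma_j,k_j)$ be its twist by $jH$. Then $1-k_j=b(H\gamma_j)+O(1)$, and for $j\gg0$
\[
\GV_{1-k_j,\gamma_j}=(-1)^{\chi_{u_j}-1}\chi_{u_j}\,J(u)\neq0 .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Only terms with $r\leq1$ occur in $U_{m,s}$. By \ref{cutoff} with $G=1$, in the $K$-range and in large degree, $Z$ agrees with the finite sum $-\sum_{D'}\sum_{i\leq i_0}f_{D',i}$, where $D'\in\cD$ has degree $m$. By \ref{type}, $\ord_qZ_\beta\geq-b(H\beta)-C$ for some $C$ and all $\beta$. By \ref{separate}, for $j\gg0$ the lowest term of $Z_{\gamma_j}$ comes from $f_{D,0}$ alone, and equals $-\chi_{u_j}\Omega(u_j)q^{k_j}$.

We now pass to GV invariants. If $d=d_1+\dots+d_r$ with $r\geq2$ and all $d_i\geq1$, then $\sum d_i^2\leq d^2-(r-1)d$. For large $d$ this gives $\sum(b(d_i)+C)\leq b(d)-d/4m$. So for $H\beta=d$, the series $Z_\beta$ and $(\log Z)_\beta$ agree in orders below $-b(d)+d/4m$. By M\"obius inversion of \eqref{GV},
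\[
\sum_g\GV_{g,\beta}\,(2-q-q^{-1})^{g-1}=\sum_{r\mid\beta}\frac{\mu(r)}{r}(\log Z)_{\beta/r}(q^r),
\]
and the terms with $r\geq2$ have order at least $-d^2/4m-O(d)$. Since the lowest term of $(2-q-q^{-1})^{g-1}$ is $(-q)^{1-g}$, both statements follow.
\end{proof}

\begin{example}
On the quintic, $m=5$ and one may take $u=(H,0,0)$, for which $J(u)=5$ \cite{AFKPS}. Then $\gamma_j$ has degree $5j$, the genus in \ref{growth}(2) is $1+5j(j+1)/2$, and $\chi_{u_j}=5+5j(j-1)/2$. The resulting formula agrees with the extremal invariants computed in \cite{LiuR,AFKPS}.
\end{example}

\section{Reconstruction and Obstructions}\label{sec:unique}

In \S\ref{sec:matching} we prove that the large genus part of $Z$ determines the operators $U_{M,s}$. The main results follow in \S\ref{sec:recon} and \S\ref{sec:obs}.

\subsection{Uniqueness of the equation}\label{sec:matching}

\begin{notation}\label{settings}
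We compare the data $(Z,\Omega)$ of $X$ with a second set of data $(Z',\Omega')$, in either of two settings. Primes refer to the second set.
\begin{enumerate}[label=(\Alph*)]
\item $X'=X$, and $\psi\colon\N_1\to\C^*$ is a character. The series $Z'$ is obtained from $Z$ by $x^\beta\mapsto\psi(\beta)x^\beta$, and $\Omega'(D,\gamma,k)=\psi(\gamma)\Omega(D,\gamma,k)$.
\item $X'$ is a Calabi--Yau threefold whose lattices $\N_1$ and $\N^1$ are identified with those of $X$, compatibly with duality, so that $H$ is ample on both. The data $(Z',\Omega')$ are those of $(X',H)$.
\end{enumerate}
Write $(DL)'\in\N_1$ for the product of $D,L\in\N^1$ on $X'$, and set $G=Z'/Z\in\A$.
\end{notation}

The results \ref{equation}, \ref{type} and \ref{cutoff} hold for the second set of data. In setting (A) this follows by substitution, which only multiplies $c_D$ by $\psi(HD)$.

\begin{theorem}\label{unique}
In either setting, suppose that $G$ is subquadratic. Then $\cD=\cD'$, and every $D\in\cD$ satisfies
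\begin{equation}\label{match}
\Theta_D=\Theta'_D,\quad p(D)=p'(D),\quad T_DG=G,\quad DL=(DL)'\ \text{ for all }L\in\N^1 .
\end{equation}
\end{theorem}
\begin{proof}
We treat the two settings together, except that in (3) the proof for (B) uses the theorem for (A). We induct on $m\geq1$. Assume that $\cD$ and $\cD'$ have the same elements of degree less than $m$, where degrees are computed on $X$ and $X'$ respectively, and that these elements satisfy \eqref{match}.

(1) We first cancel the terms of lower degree.

Write $U_{m,s}=U^<+U^=$, where $U^=$ is the sum of $\Omega(u)\Delta_u$ over $\deg D=m$ and $\sigma(u)\geq s$. Then $U^<$ involves only divisors of degree less than $m$. For these, \eqref{match} shows that all the ingredients of \ref{operator} agree for the two sets of data, so $U^<=U'^<$. Moreover $T_DG=G$ means that $D\beta=0$ on the support of $G$, so $U^<$ commutes with multiplication by $G$. Hence
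\[
G\cdot U_{m,s}Z-U'_{m,s}Z'=G\cdot U^=Z-U'^=Z' .
\]
Define $f_{D,i}$ by \ref{fDi} using $G$, and define $f'_{D',i}$ using the series $1$ in place of $G$.

For each $(\xi,\lambda)$, let $F_{\xi,\lambda}=f_{D,i}-f'_{D',i'}$, where $D\in\cD$, $D'\in\cD'$ and $i,i'\geq0$ are determined by
\[
HD=\xi=(HD')',\qquad\lambda_D-i=\lambda=\lambda'_{D'}-i' .
\]
These indices are unique by hard Lefschetz, and a term is omitted if its indices do not exist. The function $F_{\xi,\lambda}$ has type $(\xi,\lambda)$. Only finitely many $\xi$ occur, and $\lambda$ is bounded above. By \ref{cutoff}, for every $K$ and every sufficiently negative $\lambda_0$, the finite sum $\sum_{\xi}\sum_{\lambda\geq\lambda_0}F_{\xi,\lambda}$ vanishes on the $K$-range in large degree.

We claim that every $F_{\xi,\lambda}$ is zero. If not, take a non-zero one with $\lambda$ maximal. By \ref{separate}, it vanishes for $j\gg0$ along each orbit of $\phi_{\xi,\lambda}$. A sum of functions $c^jP(j)$ that vanishes for $j\gg0$ is zero, which is a contradiction.

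(2) We next compare the coefficients.

Since $f_{D,0}\neq0$ and $f'_{D',0}\neq0$, it follows from (1) that there is a bijection $D\mapsto D'$ between the elements of degree $m$ in $\cD$ and in $\cD'$, such that
\[
HD=(HD')',\qquad\lambda_D=\lambda'_{D'},\qquad f_{D,i}=f'_{D',i}\ \text{ for all }i .
\]
Compare the two sides along orbits using \ref{type}. The case $i=0$ gives $c_D=c'_{D'}$, and the coefficients of $j^2$ then give $\Theta_DA_{D,i}=\Theta'_{D'}A'_{D',i}$ for all $i$. In particular $\Theta_D=\Theta'_{D'}$.

By \ref{depth}, each part of $\Theta_D$ of fixed degree lies in the integral domain $\C[\N_1](\!(q)\!)$. Some such part is non-zero, so $A_{D,i}=A'_{D',i}$ for all $i$. That is, $G\cdot T_DZ=T_{D'}Z'$. Taking logarithms,
\begin{equation}\label{key}
(T_D-T_{D'})\log Z=(T_{D'}-1)\log G .
\end{equation}

(3) We now prove that $D=D'$.

In setting (A), this follows from $HD=HD'$ by hard Lefschetz. In setting (B), put $L=D-D'$. The right side of \eqref{key} is subquadratic, and the coefficient of $x^\beta$ on the left is $(q^{-D\beta}-q^{-D'\beta})(\log Z)_\beta$. So the part of $\log Z$ supported on $L\beta\neq0$ is subquadratic. The theorem therefore applies to $X$ in setting (A), with $\psi(\beta)=2^{L\beta}$. It shows that $L\gamma=0$ for every $\gamma$ occurring in a triple with $J\neq0$. By \ref{ample} and \eqref{twist}, we may take $\gamma=aHL_1$ for any $L_1\in\N^1$ and $a\gg0$. Hence $HL=0$, and $L=0$.

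(4) It remains to verify \eqref{match}.

We have shown that $\Theta_D=\Theta'_D$, and \eqref{key} now gives $T_DG=G$. From $f_{D,0}=f'_{D,0}$ we obtain $\chi_u=\chi'_u$ whenever $\Omega(u)\neq0$, so $p(D)=p'(D)$.

Finally, the support of $\Theta_D$ is preserved by the twists \eqref{twist} on both $X$ and $X'$. Twisting by $L$ on $X$, and then by $-L$ on $X'$, is a translation
\[
(\gamma,k)\mapsto(\gamma+\zeta,\ k+l),\qquad\zeta=DL-(DL)',
\]
for some constant $l$. Here $H\zeta=0$, because $HD=(HD)'$. If $\zeta\neq0$, then iterating this translation or its inverse produces infinitely many points of the support with the same $H\gamma$ and with $k$ bounded above. This contradicts \ref{depth}, so $\zeta=0$.
\end{proof}

\subsection{Reconstruction}\label{sec:recon}

\begin{proof}[Proof of \textnormal{\ref{main}}]
Identify the lattices by $\Phi$, so that we are in setting (B). By hypothesis, for each $\varepsilon>0$ there is $C$ such that \eqref{agree} holds whenever $g>\varepsilon(H\beta)^2+C\,H\beta$. By \eqref{GV}, $\log G$ is subquadratic, and hence so is $G$. Thus \ref{unique} applies. By \ref{ample}, \eqref{match} holds for $D=aH$ when $a\gg0$.

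(1) The equality $T_{aH}G=G$ forces $G=1$, since $H$ is positive on the non-zero classes in the support of $G$. So $Z=Z'$, and \eqref{GV} gives the claim.

(2) The equality $p(aH)=p'(aH)$ for $a\gg0$ shows that $H^3$ and $c_2H$ take the same values on $X$ and $X'$. As $Z=Z'$, the same argument applies to every integral class that is ample on both threefolds. These are the lattice points of a non-empty open cone, so they are Zariski dense, and the claim follows.

(3) We have $J(aH,0,k)=J'(aH,0,k)$ for all $k$. By \ref{ample}, the case $k=0$ gives $|H_1(X,\Z)|=|H_1(X',\Z)|$, and then the case $k=1$ gives $\chi_{\mathrm{top}}(X)=\chi_{\mathrm{top}}(X')$. The Hodge numbers are determined by $h^{1,1}=\operatorname{rank}\N_1$ and $\chi_{\mathrm{top}}=2(h^{1,1}-h^{2,1})$.
\end{proof}

\begin{proof}[Proof of \textnormal{\ref{diffeo}}]
By Wall's theorem \cite{W}, a closed simply connected spin six-manifold with torsion-free homology is determined up to diffeomorphism by $b_3$, the cubic form and the class $p_1$. Here $p_1=-2c_2$, so (1) follows from \ref{main}. Also by \ref{main}, every $(X',H')$ has the same Hilbert polynomial as $(X,H)$. With $(X,H)$ fixed, (2) follows from Matsusaka's theorem \cite{M} that smooth polarised varieties with a given Hilbert polynomial form a bounded family.
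\end{proof}

\subsection{Obstructions and flops}\label{sec:obs}
Setting (A) of \ref{unique} gives a constraint on a single threefold.

\begin{cor}\label{lattice}
Fix $g_0$, and let $\Lambda\subseteq\N_1$ be generated by the classes $\beta$ with $\GV_{g,\beta}\neq0$ for some $g\geq g_0$. Then $L_1L_2\in\Lambda$ for all $L_1,L_2\in\N^1$, and $\Lambda$ has finite index.
\end{cor}
\begin{proof}
Let $\psi$ be a character of $\N_1/\Lambda$. By \eqref{GV}, $\log G$ involves only genera less than $g_0$, so $G$ is subquadratic. By \ref{unique} and \ref{ample}, $\psi(aHL)=1$ for all $L\in\N^1$ and all $a\gg0$, and so $\psi(HL)=1$. As $\psi$ is arbitrary, $HL\in\Lambda$. Ample classes generate $\N^1$, which gives the first claim, and hard Lefschetz gives the second.
\end{proof}

We finish with the role of the polarisation.

\begin{example}\label{flop}
Let $X\dashrightarrow X^+$ be a flop of disjoint $(-1,-1)$-curves $\mathrm C_1,\dots,\mathrm C_r$ of the same class, and identify the lattices by strict transform of divisors. By \cite{LR}, the GV invariants of $X$ and $X^+$ agree, except in genus zero in the classes $\pm\mathrm C_i$. On the other hand,
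\[
(L^+)^3=L^3-\sum_i(L\cdot\mathrm C_i)^3 .
\]
So \ref{main}(1) and \ref{main}(2) both fail for this identification, under which no class is ample on both sides. Once an ample class is given, \ref{main} shows that the invariants of large genus determine those of the flopping curves, which are the local invariants studied in \cite{T1,Z}.
\end{example}

\begin{thebibliography}{GHMMR}

\bibitem[AFKPS]{AFKPS} S.~Alexandrov, S.~Feyzbakhsh, A.~Klemm, B.~Pioline and T.~Schimannek, \emph{Quantum geometry, stability and modularity}, arXiv:2301.08066.

\bibitem[BMS]{BMS} A.~Bayer, E.~Macr\`i and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. \textbf{206} (2016).

\bibitem[BMT]{BMT} A.~Bayer, E.~Macr\`i and Y.~Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. \textbf{23} (2014).

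\bibitem[B]{B} T.~Bridgeland, \emph{Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[BW]{BW} G.~Brown and M.~Wemyss, \emph{Gopakumar--Vafa invariants do not determine flops}, Comm. Math. Phys. \textbf{361} (2018).

\bibitem[CF]{CF} Y.~Cheng and S.~Feyzbakhsh, \emph{Stability conditions on threefolds}, arXiv:2607.04788.

\bibitem[DIW]{DIW} A.~Doan, E.-N.~Ionel and T.~Walpuski, \emph{The Gopakumar--Vafa finiteness conjecture}, Ann. of Math. \textbf{204} (2026).

\bibitem[FT]{FT} S.~Feyzbakhsh and R.~P.~Thomas, \emph{Curve counting and S-duality}, \'Epijournal G\'eom. Alg\'ebrique \textbf{7} (2023), Art.~15.

\bibitem[GHMMR]{GHMMR} N.~Gendler, B.~Heidenreich, L.~McAllister, J.~Moritz and T.~Rudelius, \emph{Moduli space reconstruction and weak gravity}, arXiv:2212.10573.

\bibitem[HT]{HT} Z.~Hua and Y.~Toda, \emph{Contraction algebra and invariants of singularities}, Int. Math. Res. Not. (2018).

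\bibitem[HKQ]{HKQ} M.-X.~Huang, A.~Klemm and S.~Quackenbush, \emph{Topological string theory on compact Calabi--Yau: modularity and boundary conditions}, Lecture Notes in Phys. \textbf{757} (2009).

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[IP]{IP} E.-N.~Ionel and T.~H.~Parker, \emph{The Gopakumar--Vafa formula for symplectic manifolds}, Ann. of Math. \textbf{187} (2018).

\bibitem[La]{La} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem[LR]{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. \textbf{145} (2001).

\bibitem[LLPZ]{LLPZ} C.~Li, Z.~Liu, A.~Perry and X.~Zhao, \emph{Generalized Bogomolov--Gieseker inequalities via Frobenius}, arXiv:2610.18595.

\bibitem[Liu]{Liu} Z.~Liu, \emph{Castelnuovo bound for curves in projective 3-folds}, arXiv:2407.20161.

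\bibitem[LiuR]{LiuR} Z.~Liu and Y.~Ruan, \emph{Castelnuovo bound and higher genus Gromov--Witten invariants of quintic 3-folds}, arXiv:2210.13411.

\bibitem[M]{M} T.~Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. \textbf{94} (1972).

\bibitem[PT]{PT} R.~Pandharipande and R.~P.~Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. \textbf{178} (2009).

\bibitem[P]{P} J.~Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem[Rei]{Rei} I.~Reider, \emph{Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988).

\bibitem[Rek]{Rek} N.~Rekuski, \emph{An asymptotic $\Gamma$-BMT inequality}, arXiv:2610.31399.

\bibitem[T1]{T1} Y.~Toda, \emph{Non-commutative width and Gopakumar--Vafa invariants}, Manuscripta Math. \textbf{148} (2015).

\bibitem[T2]{T2} Y.~Toda, \emph{Stable pair invariants on Calabi--Yau threefolds containing $\mathbb P^2$}, Geom. Topol. \textbf{20} (2016).

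\bibitem[W]{W} C.~T.~C.~Wall, \emph{Classification problems in differential topology V. On certain 6-manifolds}, Invent. Math. \textbf{1} (1966).

\bibitem[Z]{Z} H.~Zhang, \emph{Gopakumar--Vafa invariants associated to $cA_n$ singularities}, arXiv preprint, 2025.

\end{thebibliography}

\end{document}
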